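# The non-nef locus equals the restricted base locus over every excellent base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-nef locus and the restricted base locus of an ℝ-Cartier divisor coincide on every normal scheme projective over an excellent base. This is the conjecture of Boucksom–Broustet–Pacienza, in the relative form posed by Iwane. No hypothesis on singularities or characteristic is needed. We deduce it from a uniform approximation theorem for divisorial families of ideals in excellent normal local rings. That theorem also gives continuity of non-Archimedean envelopes over every complete discretely valued field.

## 1. Introduction

Let $X\to S$ be a projective surjective morphism of integral excellent schemes with $X$ normal, and let $D$ be an ℝ-Cartier ℝ-divisor on $X$. We use the definitions of [Iw, §3]. They are local on $S$, so we recall them for $S$ affine.

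For a ℚ-Cartier ℚ-divisor $M$, let $\mathbf B(M)$ be its stable base locus. For a real valuation $v$ centered on $X$, put
$$v(\|M\|)=\inf\{v(s)/k:\ k\ge1,\ kM\text{ Cartier},\ 0\ne s\in H^0(X,kM)\}.$$
Let $A$ run through the ample ℝ-divisors such that $D+A$ is ℚ-Cartier. The *restricted base locus* is $\mathbf B_-(D/S)=\bigcup_A\mathbf B(D+A)$.

If $D$ is pseudo-effective over $S$, put $v_{\rm num}(D/S)=\sup_A v(\|D+A\|)$. The *non-nef locus* $\operatorname{NNef}(D/S)$ is the union of the closures of the centers of the divisorial valuations with $v_{\rm num}(D/S)>0$. If $D$ is not pseudo-effective, both loci equal $X$.

Equality of the two loci was conjectured over a field in [BBP, Conjecture 2.7], and in the above generality in [Iw, Conjecture 1.2].

### Previous results

Over a field of characteristic zero, equality was proved for smooth varieties in [Na, ELMNP] and for klt varieties in [CdB]. In characteristic $p$, it was proved for smooth varieties in [Mus] and for strongly $F$-regular varieties in [Sa, Mu1].

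In mixed characteristic, [HLS] essentially treats regular $X$ over a complete local base. Iwane's main theorem [Iw] proves equality when $S$ is a Dedekind scheme of characteristic zero and every non-closed point of $X$ is of klt type or of BCM-regular type. He also treats $\dim X\le2$ and relative versions of the klt and strongly $F$-regular cases.

A closely related problem is the envelope conjecture of non-Archimedean pluripotential theory. Wu [Wu] proved it for normal varieties over trivially or discretely valued fields of residue characteristic zero. Fang–Han–Xia [FHX] proved it over algebraically closed trivially valued fields of any characteristic. Continuity of envelopes over a trivially valued field can be used to deduce equality of the two loci over that field. So I claim no novelty for Theorem A when $S$ is the spectrum of a field covered by [Wu] or [FHX].

### New results

**Theorem A.** *Let $X\to S$ be a projective surjective morphism of integral excellent schemes with $X$ normal. For every ℝ-Cartier ℝ-divisor $D$ on $X$,*
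$$\operatorname{NNef}(D/S)=\mathbf B_-(D/S).$$
*More precisely, if $D$ is pseudo-effective over $S$ and $v$ is a divisorial valuation over $X$, then $v_{\rm num}(D/S)>0$ if and only if the center of $v$ lies in $\mathbf B_-(D/S)$.*

This proves [Iw, Conjecture 1.2] in full. It removes both the singularity hypothesis and the Dedekind hypothesis from Iwane's main theorem.

The main work is a local statement. A *semivaluation* on a ring $R$ is a map $v:R\to[0,\infty]$ with $v(0)=\infty$, $v(1)=0$, $v(fg)=v(f)+v(g)$ and $v(f+g)\ge\min(v(f),v(g))$. Its *support* is the prime $v^{-1}(\infty)$. Semivaluations form a compact Hausdorff space $\mathcal V(R)$ under pointwise convergence. For a finitely generated ideal $I$, the function $v(I)=\min_{f\in I}v(f)$ is continuous in $v$. A bar over an ideal denotes integral closure.

**Theorem B.** *Let $R$ be an excellent normal local domain and let $\mathfrak c,\mathfrak d$ be nonzero ideals. Put*
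$$\mathfrak a_k=\overline{\mathfrak c^k}:\mathfrak d^k,\qquad \alpha(v)=\inf_{k\ge1}v(\mathfrak a_k)/k .$$

*(a) The function $\alpha$ is continuous on $\{v\in\mathcal V(R):v(\mathfrak c)<\infty\}$.*

*(b) For every rational $\varepsilon>0$ there is $m\ge1$ with $\varepsilon m\in\mathbb Z$ such that*
$$\mathfrak c^{\varepsilon mk}\,\mathfrak a_{mk}\subset\overline{\mathfrak a_m^{\,k}}\qquad\text{for all }k\ge1.$$

Part (b) is an asymptotic analogue, for singular rings, of the uniform approximation theorem of Ein–Lazarsfeld–Smith [ELS].

**Theorem C.** *Let $X$ be a normal projective variety over a complete discretely valued field $K$. Let $L$ be an ample line bundle with a continuous metric. Then*
$$P(x)=\sup\Big\{\tfrac1j\log\frac{\|s(x)\|}{\|s\|_{\sup}}:\ j\ge1,\ 0\ne s\in H^0(X,jL)\Big\}$$
*is continuous on the Berkovich space $X^{\rm an}$.*

This is continuity of envelopes. In positive residue characteristic, for instance over $\mathbb Q_p$, the previous general unconditional results known to me concern smooth varieties of dimension at most two (see the introduction of [Wu]).

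### Method and credit

Big Cohen–Macaulay algebras give continuity of $\alpha$ away from the ramification locus of a Noether normalization. We then average $\alpha$ over the inertia group $G$ of a component of the discontinuity locus. A maximum principle shows that the largest jump $\delta$ of $\alpha$ satisfies $\delta\le(1-1/|G|)\delta$, so $\delta=0$.

Combining a maximum principle with norms under finite maps goes back to Fornæss–Narasimhan [FN], and it is central in [Wu, FHX]. The latter papers use resolutions or regular alterations, which are not known to exist over general excellent bases. Section 5 replaces them by an argument that needs resolution only in dimension two. Section 3 adapts Briançon–Skoda arguments from [LT, RS] and the closure-theoretic approach to symbolic powers of Hochster–Huneke and Murayama [Mu2].

## 2. Preliminaries

Rings are Noetherian, except for valuation rings and big Cohen–Macaulay algebras. We use the following known results.

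**(F1) Integral closure** [HS, Chapters 6, 10, 19]. In a domain $R$, we have $f\in\overline I$ if and only if $v(f)\ge v(I)$ for all $v\in\mathcal V(R)$. Membership in any $\overline{I^k}$ can be tested on the finitely many Rees valuations of $I$, which are positive on $I$. If $R$ is local, it can also be tested on the valuations that are positive on the maximal ideal. Semivaluations extend to integral extensions. If $R$ is excellent, normal and local, then $\widehat R$ is a normal domain and $\overline{I\widehat R}=\overline I\widehat R$.

**(F2) Big Cohen–Macaulay algebras.** An algebra over a local ring is *big CM* if every system of parameters is a regular sequence on it. Every local homomorphism of complete local domains extends to a homomorphism between big CM algebras over them ([An, Theorem 1.1.1], and [HH] in equal characteristic). A big CM algebra over a regular local ring is flat. If $B$ is big CM over a complete local domain $R$, then $IB\cap R\subset\overline I$ for every ideal $I$ [Ho, 2.4 and 5.10].

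**(F3) Chevalley's lemma.** In a complete local ring, a decreasing sequence of ideals with zero intersection is eventually contained in any given power of the maximal ideal.

**(F4) A weak form of Izumi's theorem** [Re]. Let $(O,\mathfrak n)$ be an excellent normal local domain and $v$ a divisorial valuation centered at $\mathfrak n$. For each $N$ there is $N'$ such that $f\in O$ and $v(f)\ge N'$ imply $f\in\mathfrak n^N$.

**(F5) Inertia** [Ra, Chapter X]. Let $R$ be the integral closure of a normal domain $R_0$ in a finite Galois extension, and let $\mathfrak p$ be a prime of $R$. Its inertia group $G$ consists of the Galois automorphisms $\sigma$ with $\sigma f-f\in\mathfrak p$ for all $f\in R$. Then $R^G$ is étale over $R_0$ at $\mathfrak p\cap R^G$.

### The two forms of Theorem B

We have $\mathfrak a_k\mathfrak a_l\subset\mathfrak a_{k+l}$ and $\mathfrak c^k\subset\mathfrak a_k$. Hence $v(\mathfrak a_{j!})/j!$ decreases to $\alpha(v)$. So $\alpha$ is upper semicontinuous and homogeneous, and $0\le\alpha(v)\le v(\mathfrak c)$.

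By (F1), the containments in (b) are equivalent to
$$v(\mathfrak a_m)/m\le\alpha(v)+\varepsilon\,v(\mathfrak c)\qquad\text{for all }v\in\mathcal V(R).\tag{1}$$
Thus (b) implies (a) by locally uniform convergence. Conversely, (a) implies (1) by Dini's theorem on the compact set $\{v(\mathfrak c)=1\}$ and homogeneity; the cases $v(\mathfrak c)\in\{0,\infty\}$ are trivial. So (a) and (b) are equivalent.

### The spaces $V_t$

For a nonzero nonunit $t\in R$, let $V_t=\{v\in\mathcal V(R):v(t)=1\}$. This space is compact. A *$t$-ideal* is an ideal containing a power of $t$. Its Rees valuations lie in $V_t$ after scaling, so membership in its integral closure can be tested on $V_t$.

An *ideal function* on $V_t$ is a function $v\mapsto v(J)/k$, where $J$ is a $t$-ideal and $k\ge1$. Adding a nonnegative rational constant to an ideal function gives an ideal function.

Differences of ideal functions form a ℚ-vector space that is closed under minima and contains the rational constants. It separates points, as the ideals $(f,t^N)$ show. By the Stone–Weierstrass theorem, it is dense in $C^0(V_t)$.

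## 3. A uniform estimate for colon ideals

The first lemma is a known form of the Briançon–Skoda theorem (compare [LT, RS, Mu2]). We include a proof valid in all characteristics.

**Lemma 3.1.** *Let $(R,\mathfrak m)$ be a complete local domain of dimension $d\ge1$, and let $\mathfrak b$ be an $\mathfrak m$-primary ideal. There is a big CM $R$-algebra $B$ with $\overline{\mathfrak b^{k+d-1}}\subset\mathfrak b^kB$ for all $k\ge1$.*

*Proof.* After passing to a finite extension domain with a large enough residue field, $\mathfrak b$ has a reduction $\mathfrak q=(x_1,\dots,x_d)$. The domain $\mathcal R=\bigoplus_{n\ge0}\overline{\mathfrak q^n}u^n$ is finite over $R[\mathfrak qu]$. Its maximal ideal $\mathfrak n=\mathfrak m+\mathcal R_+$ has height $d+1$.

The completion of $\mathcal R_{\mathfrak n}$ is equidimensional and maps onto $R=\mathcal R/\mathcal R_+$. Divide it by a minimal prime contained in the kernel, and apply (F2). We get a big CM $\mathcal R_{\mathfrak n}$-algebra $B_1$, a big CM $R$-algebra $B$, and a compatible map $B_1\to B$.

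Let $I_1=(x_1,\dots,x_d)\mathcal R$ and $I_2=(x_1u,\dots,x_du)\mathcal R$. Then $\sqrt{I_1+I_2}=\mathfrak n$, and $I_1\cap I_2$ has the same radical as $(x_1^2u,\dots,x_d^2u)$. Since $H^d_{\mathfrak n}(B_1)=0$, the Mayer–Vietoris map
$$H^d_{I_1}(B_1)\oplus H^d_{I_2}(B_1)\to H^d_{I_1\cap I_2}(B_1)$$
is injective.

Let $f\in\overline{\mathfrak q^{k+d-1}}$, and let $a\in\mathbb Z_{>0}^d$ satisfy $|a|\le k+d-1$. The Čech classes $[f/x^a]$ and $[fu^{|a|}/(xu)^a]$ have the same image in $H^d_{I_1\cap I_2}(B_1)$. So both vanish, and hence $[f/x^a]=0$ in $H^d_{\mathfrak q}(B)$.

Suppose $f\in\mathfrak q^jB$ with $j<k$, and write $f=\sum_{|\mu|=j}c_\mu x^\mu$. Taking $a=\mu+(1,\dots,1)$ gives $[c_\mu/(x_1\cdots x_d)]=0$. Since $x_1,\dots,x_d$ is regular on $B$, this means $c_\mu\in\mathfrak qB$. So $f\in\mathfrak q^{j+1}B$. By induction $f\in\mathfrak q^kB$. ∎

For a finite extension $R_0\subset R'$, let $\mu:R'\otimes_{R_0}R'\to R'$ be multiplication. The *Noether different* is the ideal $\mathfrak N(R'/R_0)=\mu(\operatorname{Ann}\ker\mu)$. By Nakayama's lemma, it is not contained in any prime at which $R'$ is unramified over $R_0$.

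**Proposition 3.2.** *Let $R_0\subset R'\subset R$ be finite extensions of complete local domains of dimension $d\ge1$, with $R_0$ regular. Let $h\in\mathfrak N(R'/R_0)$, let $I,I'$ be ideals of $R'$, and put $J_k=I^k:_{R'}I'^k$. If $f\in R$ and $m\ge1$ satisfy $fI'^m\subset\overline{I^mR}$, then*
$$v(J_k)\le\frac km\,v(f)+v(h)+d\,v(I)$$
*for all $k\ge1$ and all $v\in\mathcal V(R)$.*

*Proof.* We may assume that $I$ lies in the maximal ideal $\mathfrak m'$ of $R'$. Let $R''$ be a domain obtained by adjoining an $m$-th root of $f$ to $R$. Take $c\in I^d$ and put $\gamma=cf^{k/m}$. By (F1), $\gamma I'^k\subset\overline{I^{k+d}R''}$.

For $N\ge1$ put $I_N=I^k+\mathfrak m'^N$. Lemma 3.1, applied to $(I+\mathfrak m'^N)R''$, gives a big CM $R''$-algebra $B$ with $\gamma I'^k\subset I_NB$.

Since $B$ is flat over $R_0$, the module $M=R'\otimes_{R_0}B$ is flat over $R'$ through the first factor. Write $h=\mu(e)$ with $e\ker\mu=0$. The map $s:B\to M$, $s(b)=e(1\otimes b)$, is $R'$-linear. Its composite with the multiplication map $M\to B$ is multiplication by $h$.

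We have $I'^ks(\gamma)\subset I_NM$. By flatness, $s(\gamma)\in(I_N:I'^k)M$. Hence $h\gamma\in(I_N:I'^k)B$, and (F2) gives
$$h\gamma\in\overline{(I_N:I'^k)R''}\qquad\text{for every }N.$$

The ideals $I_N:I'^k$ decrease and have intersection $J_k$. By (F3), applied in $R'/J_k$, we get $h\gamma\in\overline{(J_k+\mathfrak m'^n)R''}$ for every $n$. Testing on valuations positive on the maximal ideal gives $h\gamma\in\overline{J_kR''}$. Now extend $v$ to $R''$ and choose $c$ with $v(c)=d\,v(I)$. ∎

## 4. Regularization and a maximum principle

In Sections 4 and 5, $R_0$ is a complete regular local ring of dimension $d\ge1$, and $R$ is its integral closure in a finite Galois extension. We take $\mathfrak c,\mathfrak d,\mathfrak a_k,\alpha$ as in Theorem B, with $\mathfrak c\ne R$.

Apply Proposition 3.2 with $R'=R$, $I=\mathfrak c$, $I'=\mathfrak d$, and note that $\mathfrak c^k:\mathfrak d^k\subset\mathfrak a_k$. For any fixed nonzero $h_0\in\mathfrak c^d\,\mathfrak N(R/R_0)$ we obtain
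$$k\alpha(v)\le v(\mathfrak a_k)\le k\alpha(v)+v(h_0)\qquad(k\ge1,\ v\in\mathcal V(R)).\tag{2}$$

Now let $\mathfrak p$ be a nonzero prime of $R$, with inertia group $G$ of order $n$. Suppose we are given
$$t\in\mathfrak c\cap\mathfrak N(R^G/R_0),\qquad t\notin\mathfrak p.$$
Write $V=V_t$. Let $V^r$, $V^{\ge r}$, $V^\infty$ be the compact subsets of $V$ on which $v(\mathfrak p)=r$, $v(\mathfrak p)\ge r$, $v(\mathfrak p)=\infty$, respectively. By compactness, the sets $V^{\ge r}$ form a basis of neighborhoods of $V^\infty$.

The group $G$ acts on $V$ by $v\mapsto v\sigma:=v\circ\sigma$, and it fixes $V^\infty$ pointwise. On $V$ we have $0\le\alpha\le1$. Let $\alpha_*$ be the largest lower semicontinuous function on $V$ that is at most $\alpha$. Put
$$\beta(v)=\frac1n\sum_{\sigma\in G}\alpha(v\sigma).$$

**Lemma 4.1 (regularization).** *Let $\theta\le\beta$ be a continuous function on $V$, and let $\varepsilon>0$. There is an ideal function $\chi$ with $\theta-\varepsilon\le\chi\le\beta+\varepsilon$ on $V$.*

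*Proof.* Replace $\theta$ by the maximum of its $G$-translates, so that it is invariant. By density there are $t$-ideals $I,I'$ and $l\ge1$ with
$$\theta(v)-\varepsilon\le\big(v(I)-v(I')\big)/l\le\theta(v)\qquad(v\in V).$$
Replacing $I,I',l$ by $\prod_\sigma\sigma I$, $\prod_\sigma\sigma I'$, $nl$, we may assume that $I$ and $I'$ are $G$-stable.

For a $G$-stable ideal $I$ we have $v(I^{n!}\cap R^G)=n!\,v(I)$. Indeed, each $f\in I$ is a root of $\prod_\sigma(U-\sigma f)=U^n+\sum_j c_jU^{n-j}$, where $c_j\in I^j\cap R^G$, and so $v(f)\ge\min_j v(c_j)/j$. After multiplying $l$ by $n!$, we may therefore take $I,I'$ to be $t$-ideals of $R^G$.

Put $J_k=I^k:_{R^G}I'^k$ and $\chi(v)=v(J_k)/(kl)$. This is an ideal function. Since $J_kI'^k\subset I^k$, we have $\chi\ge\theta-\varepsilon$.

Let $f=\prod_\sigma\sigma(f_\sigma)$ with all $f_\sigma\in\mathfrak a_m$. Then $w(f)\ge nm\,\beta(w)\ge nm\,\theta(w)$ for all $w\in V$. Hence $f^lI'^{nm}\subset\overline{I^{nm}R}$. Proposition 3.2, with $R'=R^G$ and $h=t$, gives
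$$\chi(v)\le\frac{v(f)}{nm}+\frac{1+d\,v(I)}{kl}.$$
The infimum of $v(f)/(nm)$ over all such $m$ and $f$ is $\beta(v)$. As $v(I)$ is bounded on $V$, any large $k$ works. ∎

**Lemma 4.2 (maximum principle).** *For all sufficiently large integers $r$, the following holds. If $\chi$ is an ideal function with $\alpha<\chi$ on $V^r$, then $\alpha\le\chi$ on $V^\infty$.*

*Proof.* Take $r>w(\mathfrak p)$ for all Rees valuations $w$ of $\mathfrak c$, scaled to lie in $V$.

By compactness, $v(\mathfrak a_m)/m<\chi(v)$ on $V^r$ for some $m$. Taking $m$ sufficiently divisible, write $\chi(v)=v(J_0)/m$. Put $J=J_0+\mathfrak a_m$. Then $v(J)=v(\mathfrak a_m)$ on $V^r$, and $v(J)/m\le\chi(v)$ on $V$.

Let $Y$ be the normalized blow-up of the $t$-ideal $\mathfrak e=J\mathfrak a_m(\mathfrak p+t^rR)$. It is proper over $R$ and an isomorphism where $t\ne0$, so every $v\in V$ has a center on $Y$. Let $Y^+$ be the open set where $t^r$ generates $(\mathfrak p,t^r)\mathcal O_Y$, and $Y^-$ the open set where $\mathfrak p$ generates it. These two sets cover $Y$.

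The invertible ideals $J\mathcal O_Y$ and $\mathfrak a_m\mathcal O_Y$ agree on $Y^+\cap Y^-$. By normality it suffices to check this along each prime divisor $E$ of $Y^+\cap Y^-$. If $\operatorname{ord}_E(t)=0$, both ideals are trivial along $E$. Otherwise $\operatorname{ord}_E/\operatorname{ord}_E(t)$ lies in $V^r$.

So there is an invertible ideal $\mathcal L\supset\mathfrak a_m\mathcal O_Y$ that equals $J\mathcal O_Y$ on $Y^+$ and $\mathfrak a_m\mathcal O_Y$ on $Y^-$.

We claim that $\mathcal L$ is nef on the closed fibre. Let $C$ be an integral curve in that fibre. If $C\subset Y^+$, then $\mathcal L|_C$ is globally generated. Otherwise $C$ meets $Y^-$, and the map from the globally generated line bundle $\mathfrak a_m\mathcal O_Y$ to $\mathcal L$ is nonzero on $C$. In both cases $\deg\mathcal L|_C\ge0$.

Since $\mathfrak e\mathcal O_Y$ is ample, Kleiman's theorem shows that $\mathcal L^N\mathfrak e$ is ample on the closed fibre for every $N\ge1$. As $R$ is local, it is ample on $Y$. Choose $l\ge1$ such that $\mathcal L^{Nl}\mathfrak e^l$ is globally generated. Its sections are elements of $H^0(Y,\mathcal O_Y)=R$.

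Each Rees valuation $w$ of $\mathfrak c$ has its center in $Y^-$. So every such section $f$ satisfies
$$w(f)\ge Nl\,w(\mathfrak a_m)\ge Nlm\,\big(w(\mathfrak c)-w(\mathfrak d)\big).$$
Hence $f\in\mathfrak a_{Nlm}$.

A point $v\in V^\infty$ has its center in $Y^+$. Choosing a section $f$ that generates at this center gives
$$\alpha(v)\le\frac{v(J)}m+\frac{v(\mathfrak e)}{Nm}.$$
Since $v(\mathfrak e)$ is finite, letting $N\to\infty$ finishes the proof. ∎

## 5. Averaging does not change the limit along $\mathfrak p$

A *corner* is a two-dimensional regular local ring $T\supset R$, essentially of finite type over $R$ and with the same fraction field, together with regular parameters $z,\pi$ such that
$$\mathfrak p\subset zT,\qquad tT=\pi^aT\quad\text{for some }a\ge1 .$$

For real $s>0$, let $w_s$ be the monomial valuation with $w_s(z)=s$ and $w_s(\pi)=1$. Thus $w_s(f)\ge\lambda$ exactly when $f$ lies in the ideal generated by the $z^i\pi^j$ with $si+j\ge\lambda$. For fixed $f\ne0$ in $T$, the function $w_s(f)$ is nondecreasing in $s$ and is $O(s+1)$.

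For $\sigma\in G$, the function $s\mapsto\alpha(w_s\sigma)$ is nondecreasing and at most $a$. Let $\ell_\sigma$ be its limit as $s\to\infty$.

**Lemma 5.1.** *The limit $\ell_\sigma$ is independent of $\sigma$. In particular, $(\alpha-\beta)(w_s/a)\to0$ as $s\to\infty$.*

*Proof.* Fix $\sigma,\tau\in G$ and put $\rho=\tau\sigma^{-1}$. We show that $\ell_\sigma\le\ell_\tau$.

We may replace $T$ by the corner $T_e=T[z/\pi^e]_{(z/\pi^e,\pi)}$ for any $e\ge0$. This shifts the parameter $s$ by $e$. It does not change the limits, the ring $T_{(z)}$, or the DVR $T/zT$.

Any element of $T_{(z)}$ whose class modulo $z$ lies in $T/zT$ belongs to $T_e$ for all large $e$. To see this, write it as $b+zc/u$ with $b,c\in T$ and $u=\pi^ju_0+zu_1$, where $u_0,u_1\in T$ and $u_0$ is a unit. Then $u/\pi^j$ is a unit of $T_e$ for $e>j$.

**Step 1: reduction to a one-dimensional center.** Let $\mathfrak P=zT\cap R$. Since $\mathfrak P\supset\mathfrak p$, the automorphism $\rho$ preserves $\mathfrak P$ and acts trivially on its residue field $\kappa(\mathfrak P)$.

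Let $O$ be the localization of $R/\mathfrak P$ at the center of $T/zT$, and let $W=(T/zT)\cap\kappa(\mathfrak P)$. Write $\kappa_O\subset\kappa_W\subset\kappa_T$ for the residue fields. Let $\nu$ be the transcendence degree of $\operatorname{Frac}(T/zT)$ over $\kappa(\mathfrak P)$. The dimension formula gives
$$1+\operatorname{trdeg}(\kappa_T/\kappa_O)=\dim O+\nu .$$
Also $\operatorname{trdeg}(\kappa_T/\kappa_W)\le\nu$, as for any extension of valued fields. Hence $\operatorname{trdeg}(\kappa_W/\kappa_O)\ge q:=\dim O-1$.

Choose $y_1,\dots,y_q\in R_{\mathfrak P}$ whose classes lie in $W$ and have algebraically independent residues over $\kappa_O$. After replacing $T$ by some $T_e$, all $y_i$ and $\rho y_i$ lie in $T$. From now on $T$ is fixed.

Let $R_1\subset R_{\mathfrak P}$ be the normalization of $R[y_1,\dots,y_q]$, localized at the center of $T$. The inclusion $\iota$ and the automorphism $\rho$ both map this normalization into $T$, and they agree modulo $z$. So they define local homomorphisms $\iota,\rho:R_1\to T$ that agree modulo $z$. The dimension formula over $O$ gives
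$$\dim R_1/(zT\cap R_1)\le\dim O-q=1.$$

Pass to completions. The maps $\iota,\rho:\widehat R_1\to\widehat T$ still agree modulo $z$, and $\widehat R_1$ is a normal domain. Put
$$Q=\iota^{-1}(z\widehat T)=\rho^{-1}(z\widehat T).$$
The nonunit $t$ is not in $Q$, so $\dim\widehat R_1/Q=1$.

**Step 2: a comparison modulo powers of $z$.** We claim that for each $N\ge1$ there are $N'$ and $c$ such that, for all $f\in R$ and $j\ge0$,
$$f\in(z^{N'},t^{j+c})T\ \Longrightarrow\ \rho f\in(z^N,t^j)T.\tag{3}$$

Form $T\otimes_{R_1}\widehat R_1$ using $\iota$. It is essentially of finite type over $\widehat R_1$, and by flatness it lies in $\operatorname{Frac}\widehat R_1$. The ideal $(z,\pi)$ is maximal in it, with completion $\widehat T$. Its localization at that ideal is therefore regular with parameters $z,\pi$. Hence $\operatorname{ord}_z\circ\,\iota$ is a divisorial valuation on $\widehat R_1$ with center $Q$.

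By (F4) for $(\widehat R_1)_Q$, there is $N'\ge1$ such that $\mathfrak q:=\iota^{-1}(z^{N'}\widehat T)$ lies in the symbolic power $Q^{(N)}$. The ideal $\rho^{-1}(z^N\widehat T)$ is $Q$-primary and contains $Q^N$. Therefore
$$\rho(\mathfrak q)\subset z^N\widehat T.$$

The complete local ring $\Lambda=\widehat R_1/\mathfrak q$ has dimension one, and $t\Lambda$ is primary to its maximal ideal. The ring $\Lambda$ embeds in $M=\widehat T/z^{N'}\widehat T$, where $t$ is a nonzerodivisor. The ideals $\Lambda\cap t^iM$ have zero intersection. By (F3), $\Lambda\cap t^{c+1}M\subset t\Lambda$ for some $c$. Cancelling $t$ and using induction gives $\Lambda\cap t^{j+c}M\subset t^j\Lambda$ for all $j$.

So the hypothesis of (3) implies $f\in t^j\widehat R_1+\mathfrak q$. Since $\rho t=t$, we get $\rho f\in(z^N,t^j)\widehat T\cap T=(z^N,t^j)T$. This proves (3).

**Step 3: comparison of the limits.** We may assume $\ell_\sigma>0$. Take $0<\lambda<\ell_\sigma$, and choose $s_0$ with $\alpha(w_{s_0}\sigma)\ge\lambda$. Then $w_{s_0}(\sigma\mathfrak a_k)\ge k\lambda$ for all $k$.

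Fix $N$, and take $N'$ as in Step 2. For large $k$,
$$\sigma\mathfrak a_k\subset\big(z^{N'},\pi^{\lfloor k\lambda-s_0N'\rfloor}\big)T.$$
By (3), there is a constant $C_N$ such that $w_s(\tau\mathfrak a_k)\ge\min(Ns,\,k\lambda-C_N)$ for all $s$ and all large $k$.

On the other hand, (2) gives
$$w_s(\tau\mathfrak a_k)\le k\ell_\tau+w_s(\tau h_0)\le k\ell_\tau+C(s+1),$$
where $C$ is independent of $N$, $k$ and $s$. Take $s=k\lambda/N$, divide by $k$, and let $k\to\infty$. We obtain
$$\lambda\le\ell_\tau+C\lambda/N.$$
Now let $N\to\infty$, and then $\lambda\to\ell_\sigma$. ∎

**Lemma 5.2.** *Let $\chi$ be an ideal function and $\varepsilon>0$. If $\chi\le\beta+\varepsilon$ on $V$, then $\chi\le\alpha_*+\varepsilon$ on $V^\infty$.*

*Proof.* We may assume $V^\infty\ne\emptyset$. Write $\chi(v)=v(J)/k$. Let $Y$ be the normalized blow-up of $J\mathfrak p$, and let $\zeta$ denote a local generator of $\mathfrak p\mathcal O_Y$. For an integer $r\ge1$, let $Y_r\to Y$ be the relative spectrum of the integral closure of $\mathcal O_Y[\zeta/t^r]$ in $\mathcal O_Y[1/t]$. It is normal, birational and of finite type over $Y$.

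Let $\mathcal E_r$ be the finite set of prime divisors of $Y_r$ on which $t$ vanishes. For $E\in\mathcal E_r$ put $v_E=\operatorname{ord}_E/\operatorname{ord}_E(t)\in V^{\ge r}$. Let
$$\mu_r=\min_{E\in\mathcal E_r}(\alpha-\chi)(v_E).$$

**Step 1: $\alpha-\chi\ge\mu_r$ on $V^{\ge r}$.** Let $v\in V^{\ge r}$. Choose a closed point in the fibre of $Y$ over the support of $v$, and extend $v$ to its residue field. Let $O_v$ be the valuation ring. Properness gives a map $\operatorname{Spec}O_v\to Y$. It factors through $Y_r$, because $t\ne0$ in $O_v$ and $\mathfrak pO_v\subset t^rO_v$. In particular $\mathcal E_r\ne\emptyset$.

Let $\lambda\le\mu_r$ be rational and let $f\in\mathfrak a_m$. For sufficiently divisible $N$, the element $f^N$ is a section of the invertible fractional ideal $t^{Nm\lambda}J^{Nm/k}\mathcal O_{Y_r}$. Indeed, this holds along each $E\in\mathcal E_r$ by the choice of $\lambda$, and the ideal is trivial along all other prime divisors. Pulling back to $O_v$ gives $v(f)/m\ge\chi(v)+\lambda$. This proves Step 1.

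**Step 2: for large $r$, all $v_E$ come from finitely many corners.** We use the following observation.

> On a fixed normal model where $\mathfrak p$ is invertible, a valuation with $v(t)=1$ and $v(\mathfrak p)$ large enough has its center on a component of $\operatorname{div}(t)$ and also on a component of $\operatorname{div}(\zeta)$ not contained in $\operatorname{div}(t)$.

Indeed, for a suitable fixed $r_0$, the function $t^{r_0}/\zeta$ is regular away from the components of the second kind.

Let $r$ be large, let $E\in\mathcal E_r$, and let $\xi\in Y$ be the center of $v_E$. By the observation, $\dim\mathcal O_{Y,\xi}\ge2$. The dimension formula gives
$$\dim\mathcal O_{Y,\xi}=1+\operatorname{trdeg}(\kappa(E)/\kappa(\xi)).$$
The field $\kappa(E)$ is finite over the field generated over $\kappa(\xi)$ by the residue of $\zeta/t^r$. Hence $\dim\mathcal O_{Y,\xi}=2$, and that residue is transcendental over $\kappa(\xi)$.

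So $\xi$ is a generic point of the intersection of two distinct components of $\operatorname{div}(t\zeta)$. There are only finitely many such points. For each of them, fix a log resolution of $(\operatorname{Spec}\mathcal O_{Y,\xi},\operatorname{div}(t\zeta))$. It exists by Lipman's resolution of excellent surfaces [Li], followed by point blow-ups.

Apply the observation to these resolutions. For large $r$, the center of $v_E$ is one of finitely many crossing points. Its local ring is a corner $(T,z,\pi)$ whose residue field $\kappa_T$ is finite over $\kappa(\xi)$. Up to units, $t=\pi^a$ and $\zeta=z^b\pi^c$ with $a,b\ge1$. Thus $z^b/\pi^{ra-c}$ has $v_E$-value zero, and its residue is transcendental over $\kappa_T$.

It follows that
$$v_E=w_s/a,\qquad s=(ra-c)/b.$$
Indeed, these two valuations agree on monomials. Consider a nonempty sum of distinct monomials of equal weight with unit coefficients. After division by one of the monomials, its residue is a nonzero Laurent polynomial over $\kappa_T$ in a transcendental element. So no cancellation occurs, and the valuations agree on $T$.

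**Step 3.** By hypothesis, $(\alpha-\chi)(v_E)\ge(\alpha-\beta)(v_E)-\varepsilon$. Only finitely many corners occur in Step 2, and $s\to\infty$ as $r\to\infty$. Lemma 5.1 therefore gives $\liminf_r\mu_r\ge-\varepsilon$.

Each $V^{\ge r}$ is a neighborhood of $V^\infty$, and $\chi$ is continuous. By Step 1, $\alpha_*-\chi\ge\mu_r$ on $V^\infty$ for every $r$. The lemma follows. ∎

## 6. Proof of Theorem B

We may assume $\mathfrak c\ne R$, so $\dim R\ge1$.

### Reductions

By (F1) and flatness, the ideals $\mathfrak a_k$ commute with completion, and (b) descends from $\widehat R$ to $R$. So assume $R$ is complete.

Let $R\subset\widetilde R$ be a finite extension of complete normal local domains. Define $\widetilde{\mathfrak a}_k$ and $\widetilde\alpha$ using $\mathfrak c\widetilde R$ and $\mathfrak d\widetilde R$. We claim that
$$\widetilde\alpha(v)=\alpha(v|_R).$$
The inequality $\le$ holds because $\mathfrak a_k\subset\widetilde{\mathfrak a}_k$.

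For the converse, let $f\in\widetilde{\mathfrak a}_k$ have minimal polynomial $U^e+\sum_j c_jU^{e-j}$ over $\operatorname{Frac}R$. By normality, $c_j\in R$. Let $R^\dagger$ be the integral closure of $R$ in a normal closure of $\operatorname{Frac}\widetilde R$. Every conjugate $f'$ of $f$ satisfies $f'\mathfrak d^k\subset\overline{\mathfrak c^kR^\dagger}$. So $c_j\mathfrak d^{jk}\subset\overline{\mathfrak c^{jk}R^\dagger}\cap R=\overline{\mathfrak c^{jk}}$, that is, $c_j\in\mathfrak a_{jk}$. Hence $v(f)\ge\min_jv(c_j)/j\ge k\alpha(v|_R)$, which proves the claim.

The restriction map $\mathcal V(\widetilde R)\to\mathcal V(R)$ is a continuous surjection of compact Hausdorff spaces. So (a) holds for $\alpha$ if and only if it holds for $\widetilde\alpha$.

By Cohen's theorem, $R$ is finite over a complete regular local subring $R_0$. Let $R^s$ be the integral closure of $R_0$ in the maximal separable subextension of $\operatorname{Frac}R$. Choose a power $q$ of the characteristic exponent such that $f^q\in R^s$ for all $f\in R$. Replace $\mathfrak c,\mathfrak d$ by the ideals generated by the $q$-th powers of their elements. This replaces $\mathfrak a_k$ by $\mathfrak a_{qk}$ and $\alpha$ by $q\alpha$. The new ideals are extended from $R^s$.

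By the claim, we may pass to $R^s$ and then to a Galois closure. We are now in the setting of Section 4.

### The discontinuity locus

Call $v\in\mathcal V(R)$ *bad* if $v(\mathfrak c)<\infty$ and $\alpha$ is discontinuous at $v$. Let $Z\subset\operatorname{Spec}R$ be the closure of the set of supports of bad points. Suppose that $Z\ne\emptyset$, and let $\mathfrak p$ be the generic point of a component of $Z$.

By (2), $v(\mathfrak a_k)/k$ converges to $\alpha(v)$ locally uniformly on $\{v(h_0)<\infty\}$. So $h_0$ vanishes on $Z$, and $\mathfrak p\ne0$. Also $\mathfrak c\not\subset\mathfrak p$, because the component contains the support of a bad point.

Let $G$ be the inertia group of $\mathfrak p$, of order $n$. By (F5), choose $h\in\mathfrak N(R^G/R_0)\setminus\mathfrak p$. Choose $t_0\in\mathfrak c\setminus\mathfrak p$ vanishing on the other components of $Z$, and put
$$t=h\prod_{\sigma\in G}\sigma t_0 .$$
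Sections 4 and 5 apply to $\mathfrak p$ and $t$. A point of $V\setminus V^\infty$ has its support outside $Z$. Hence
$$\alpha=\alpha_*\quad\text{on }V\setminus V^\infty.\tag{4}$$

### The contraction

Let $\delta=\sup_V(\alpha-\alpha_*)\in[0,1]$. We show that $\delta=0$. Fix a rational $\varepsilon>0$ and a rational $\lambda$ with
$$\tfrac{n-1}n\delta+\varepsilon\le\lambda\le\tfrac{n-1}n\delta+2\varepsilon .$$

For $\sigma\in G$, the function $v\mapsto\alpha(v)-\alpha_*(v\sigma)$ is upper semicontinuous. It is at most $\delta$ on $V^\infty$, because $\sigma$ fixes $V^\infty$ pointwise. So for a large integer $r$, all these functions are less than $\delta+\varepsilon$ on $V^{\ge r}$. Take $r$ large enough for Lemma 4.2 as well.

The function $\gamma(v)=\frac1n\sum_\sigma\alpha_*(v\sigma)$ is lower semicontinuous and at most $\beta$. On $V^r$, the term $\sigma=1$ contributes nothing to $\alpha-\gamma$, by (4). Therefore
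$$\alpha-\gamma\le\tfrac{n-1}n(\delta+\varepsilon)<\lambda\quad\text{on }V^r.$$

The function $\gamma$ is the supremum of the directed family of its continuous minorants, and $\alpha$ is upper semicontinuous. By compactness there is a continuous $\theta\le\gamma$ on $V$ with $\alpha<\theta+\lambda$ on $V^r$.

Lemma 4.1 gives an ideal function $\chi$ with $\theta-\varepsilon\le\chi\le\beta+\varepsilon$. Then $\alpha<\chi+\lambda+\varepsilon$ on $V^r$. Lemmas 4.2 and 5.2 now give
$$\alpha\le\chi+\lambda+\varepsilon\le\alpha_*+\lambda+2\varepsilon\quad\text{on }V^\infty .$$
Together with (4), this yields $\delta\le\frac{n-1}n\delta+4\varepsilon$. Since $\varepsilon$ is arbitrary, $\delta=0$.

Thus $\alpha$ is continuous on $V$. By homogeneity it is continuous on the open set $\{0<v(t)<\infty\}$. It is also continuous at the points with $v(t)=0$, since $0\le\alpha(v)\le v(t)$ everywhere.

So $t$ lies in the support of every bad point, and hence $t\in\mathfrak p$. This is a contradiction. Therefore $Z=\emptyset$, which proves (a) and hence (b). ∎

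## 7. Proof of Theorem A

We may assume that $S$ is affine.

**Proposition 7.1.** *Let $L$ be a ℚ-Cartier ℚ-divisor on $X$, and let $v$ be a nontrivial real valuation with center $x\in X$. If $v(\|L\|)=0$, then $x\notin\mathbf B(L+A)$ for every ample ℚ-Cartier ℚ-divisor $A$.*

*Proof.* After scaling, $L$ is Cartier. Choose an ample Cartier divisor $H$ such that $H$, $H+L$ and $H-L$ are globally generated. Choose $g\in H^0(X,H-L)$ with $g(x)\ne0$.

The section ring $C=\bigoplus_{j\ge0}H^0(X,jH)$ is a normal domain of finite type over $S$, so it is excellent. Write its elements as $f=\sum f_j$. Put
$$\mathfrak d=C_1C,\qquad\mathfrak c=g\,H^0(X,L+H)\,C+\mathfrak d^3,\qquad\mathfrak a_k=\overline{\mathfrak c^k}:\mathfrak d^k .$$
These ideals have two properties.

*(i) If $s\in H^0(X,kL)$, then $sg^k\in\mathfrak a_k$.* Indeed, $sg^kC_1^k\subset g^kH^0(X,k(L+H))$. Since $L+H$ is globally generated, its section ring is finite over the subring generated in degrees zero and one. Hence $g^kH^0(X,k(L+H))\subset\overline{\mathfrak c^k}$.

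*(ii) If $f\in\mathfrak a_m$ and $j<2m$, then the section $f_j$ is divisible by $g^{2m-j}$.* Let $E$ be a component of $\operatorname{div}(g)$, and consider the valuation
$$u(f)=\min_j\big(j+\operatorname{ord}_E(f_j)/\operatorname{ord}_E(g)\big).$$
We have $u(\mathfrak d)=1$ and $u(\mathfrak c)\ge3$, so $u(\mathfrak a_m)\ge2m$. Thus $\operatorname{ord}_E(f_j)\ge(2m-j)\operatorname{ord}_E(g)$. Since $X$ is normal, (ii) follows.

For $r>0$ define a valuation on $C$ by
$$w_r(f)=\min_j\big(j+r\,v(f_j)\big).$$
Its center $\mathfrak M=\{f:f_0(x)=0\}$ does not depend on $r$. We have $w_r(\mathfrak c)\le3$. By (i),
$$\inf_k w_r(\mathfrak a_k)/k\le1+r\,v(\|L\|)=1 .$$

Fix a rational $\varepsilon\in(0,1/3)$. The ideals $\mathfrak a_k$ commute with localization, so we may apply Theorem B to $C_{\mathfrak M}$ in the form (1). It gives one integer $m$ such that
$$w_r(\mathfrak a_m)\le m(1+3\varepsilon)\qquad\text{for every }r>0.$$

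Choose $r$ with $r\,v(\mathfrak m_x)>2m$. Some $f\in\mathfrak a_m$ has a component $f_j$ with $j+r\,v(f_j)\le m(1+3\varepsilon)<2m$. By the choice of $r$, we have $f_j(x)\ne0$. By (ii),
$$f_j/g^{2m-j}\in H^0\big(X,(2m-j)L+2(j-m)H\big),$$
and this section does not vanish at $x$. Moreover
$$\frac{2(j-m)}{2m-j}\le\frac{6\varepsilon}{1-3\varepsilon}.$$

Since $\varepsilon$ is arbitrary and $H$ is globally generated, $x\notin\mathbf B(L+\eta H)$ for every rational $\eta>0$. For small $\eta$ the divisor $A-\eta H$ is ample, so $x\notin\mathbf B(L+A)$. ∎

*Proof of Theorem A.* We may assume that $D$ is pseudo-effective. Let $v$ be a divisorial valuation with center $x$.

If $x\notin\mathbf B_-(D/S)$, then $v(\|D+A\|)=0$ for every $A$ in the definition. So $v_{\rm num}(D/S)=0$.

Conversely, suppose that $x\in\mathbf B(D+A)$ for some such $A$. Write $A=A'+A''$, where both summands are ample and $A''$ is a ℚ-Cartier ℚ-divisor. Proposition 7.1, applied to $L=D+A'$, gives
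$$v_{\rm num}(D/S)\ge v(\|D+A'\|)>0.$$

Finally, $\mathbf B_-(D/S)$ is stable under specialization and does not contain the generic point of $X$. Every other point $x$ is the center of a divisorial valuation, for example a Rees valuation of $\mathfrak m_x$. Hence $\operatorname{NNef}(D/S)=\mathbf B_-(D/S)$. ∎

## 8. Proof of Theorem C

Let $R$ be an excellent normal local domain, $t$ a nonzero nonunit, and $\theta\in C^0(V_t)$. Put
$$\mathfrak a_k(\theta)=\{f\in R:w(f)\ge k\theta(w)\text{ for all }w\in V_t\},\qquad\alpha_\theta(w)=\inf_k w(\mathfrak a_k(\theta))/k .$$

**Lemma 8.1.** *The function $\alpha_\theta$ is continuous on $V_t$, and $w(\mathfrak a_{j!}(\theta))/j!$ converges to it uniformly.*

*Proof.* Suppose first that $\theta(w)=(w(\mathfrak c)-w(\mathfrak d))/l$ for $t$-ideals $\mathfrak c,\mathfrak d$. Then $\mathfrak a_{lk}(\theta)=\overline{\mathfrak c^k}:\mathfrak d^k$, and Theorem B gives continuity.

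Multiplication by powers of $t$ shows that $\sup|\alpha_\theta-\alpha_{\theta'}|\le\sup|\theta-\theta'|$. Continuity for general $\theta$ follows by density. Uniform convergence follows from Dini's theorem. ∎

Now take $K,X,L$ as in Theorem C. Let $\varpi$ be a uniformizer, and normalize logarithms so that $-\log|\varpi|=1$. After replacing $L$ by a multiple, choose a normal projective flat model $\mathcal X$ over the valuation ring on which $L$ extends to an ample, globally generated line bundle $\mathcal L$.

Let $C=\bigoplus_jH^0(\mathcal X,j\mathcal L)$. The ring $C_0$ is a complete DVR. Let $R$ be the localization of $C$ at its homogeneous maximal ideal, and take $t=\varpi$.

For $s\in C_j$ and $x\in X^{\rm an}$, let $v_x(s)\ge0$ be minus the logarithm of the model norm of $s$ at $x$. The given metric satisfies
$$-\log\|s(x)\|=v_x(s)+j\phi(x)$$
with $\phi$ continuous. Rescaling the metric does not change $P$, so assume $\phi>0$. Put $\nu(s)=\min_x(v_x(s)+j\phi(x))$. Then $P=Q-\phi$, where
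$$Q(x)=\sup\big\{(\nu(s)-v_x(s))/j:\ j\ge1,\ 0\ne s\in C_j\big\}.$$

By global generation, $Q\ge\min\phi$. In the supremum we may take $s\notin\varpi C_j$. For such $s$, normality of $\mathcal X$ gives $\min_xv_x(s)<1$, and so
$$\nu(s)\le j(1+\max\phi).\tag{5}$$

A point $w\in V_t$ with $\lambda=w(C_1)<\infty$ lies on the analytification of the punctured cone over $X$. It projects continuously to a point $x\in X^{\rm an}$, and $w(s)=v_x(s)+j\lambda$ for $s\in C_j$. Define
$$\theta(w)=\min\big(1,\lambda/\phi(x)\big),$$
and put $\theta(w)=1$ when $w(C_1)=\infty$. This is a continuous function on $V_t$. For $x\in X^{\rm an}$ and $\lambda>0$, the formula $w_{x,\lambda}(\sum s_j)=\min_j(v_x(s_j)+j\lambda)$ defines a point of $V_t$.

The ideal $\mathfrak a_k(\theta)$ is generated by the homogeneous $s\in C$ with $\nu(s)\ge k$. Indeed, every homogeneous $s$ satisfies $w(s)\ge\theta(w)\nu(s)$ on $V_t$. The reverse inclusion follows by testing on the points $w_{x,\phi(x)}$.

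Given $\varepsilon\in(0,1)$, Lemma 8.1 provides $m$ with $w(\mathfrak a_m(\theta))/m\le\alpha_\theta(w)+\varepsilon$ on $V_t$. Choose finitely many homogeneous generators $s_i\in C_{j_i}$ of $\mathfrak a_m(\theta)$. The function
$$Q_m(x)=\max\Big\{\min\phi,\ \max_{j_i>0}\frac{m-v_x(s_i)}{j_i}\Big\}$$
is continuous and at most $Q$.

Fix $x$ and put $w=w_{x,Q_m(x)}$. Then $w(s_i)\ge m$ for all $i$, so $\alpha_\theta(w)\ge1-\varepsilon$. For nonzero $s\in C_j$, apply this to $s^N\in\mathfrak a_{\lfloor N\nu(s)\rfloor}(\theta)$ and let $N\to\infty$. We get
$$v_x(s)+jQ_m(x)\ge(1-\varepsilon)\nu(s).$$
With (5), this gives
$$Q_m\le Q\le Q_m+\varepsilon(1+\max\phi).$$
So $Q$ is a uniform limit of continuous functions, and $P$ is continuous. ∎
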